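\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Regularity of K\"ahler-Ricci flow]{Regularity of K\"ahler-Ricci flow via one Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This note gives a short proof of the regularity theorem of Tian and Zhang for limits of the K\"ahler-Ricci flow on a Fano manifold. By solving one Monge-Amp\`ere equation we show that, at small scales, each time slice is Gromov-Hausdorff close to a metric of almost nonnegative Ricci curvature. The classical Cheeger-Colding theory then applies as it stands. The $L^p$ bound on Ricci curvature assumed by Tian and Zhang is not needed.
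\end{abstract}

\maketitle

\section{Introduction}

Fix a Fano manifold $M$ of complex dimension $n$ and a K\"ahler metric $g(0)$ in the class $2\pi c_1(M)$. By Cao \cite{Ca85}, the normalized K\"ahler-Ricci flow
\begin{equation}\label{KRF}
\partial_t g=g-\Ric(g)
\end{equation}
exists for all $t\ge0$. Perelman's estimates make its time slices precompact in the Gromov-Hausdorff topology. We consider any limit
\begin{equation}\label{limit}
(M,g(t_i))\stackrel{d_{GH}}{\longrightarrow}(M_\infty,d),\qquad t_i\to\infty .
\end{equation}

\begin{theorem}\label{main}
There is a closed set $\cS\subset M_\infty$ of Hausdorff dimension at most $2n-4$ (empty if $n=1$) such that $\cR=M_\infty\setminus\cS$ is a smooth manifold carrying a shrinking K\"ahler-Ricci soliton $g_\infty$. The space $(M_\infty,d)$ is the metric completion of $(\cR,g_\infty)$, and $g(t_i)\to g_\infty$ on $\cR$ in the $C^\infty$ Cheeger-Gromov sense.
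\end{theorem}

Tian and Zhang announced this in \cite[Theorem 2.1]{TiZh13}, and proved it in \cite{TiZh16}, under the hypothesis $\int_M|\Ric(g(t))|^p\,dv\le\Lambda$ for some $p>n$. They extended the theories of Cheeger-Colding, Cheeger-Colding-Tian and Colding-Naber to integral Ricci bounds, and then applied Perelman's pseudolocality theorem.

Without the hypothesis the statement is the Hamilton-Tian conjecture. It was proved by Chen-Wang \cite{ChWa20} and by Bamler \cite{Ba18}, who develop structure theories for singular spaces. Wang-Zhu \cite{WaZh21} obtain the soliton from the partial $C^0$ estimate of Liu-Sz\'ekelyhidi, and state the bound on Hausdorff dimension for Einstein limits. The recent proof of Tian, Q.~Zhang, Z.~Zhang, M.~Zhu and X.~Zhu \cite{TZZZZ} establishes an integral Laplacian comparison for a conformal metric, and extends the Cheeger-Colding and Cheeger-Colding-Tian theories to that metric.

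Thus the statement is known, and our contribution is the proof. Instead of extending the Cheeger-Colding theory, we change the metric so that the theory applies. To study $g(t)$ at a scale $r$, we take one implicit Euler step of length $\tau=r^{3/2}$:
\begin{equation}\label{Euler}
\frac{\eta-\omega(t-\tau)}{\tau}=\omega(t)-\Ric(\eta).
\end{equation}
Then $\Ric(\eta)\ge-\eta/\tau$, and the potential of $\eta-\omega(t)$ is $O(\tau^2)$. Since $\tau^2\ll r^2\ll\tau$, both errors are negligible at scale $r$. In Section 3 we deduce that the two metrics are Gromov-Hausdorff close at that scale. Section 4 derives an $\e$-regularity theorem, and Section 5 finishes the proof.

Apart from standard tools (the Aubin-Yau theorem, Shi's estimates, Cheeger-Gromov compactness), the results we rely on are stated in Section 2. We use no pseudolocality, no heat kernel bounds, no partial $C^0$ estimate and no integral curvature bound.

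Several ideas are borrowed. Equation \eqref{Euler} is a variant of Rubinstein's Ricci iteration \cite{Ru08} and of the continuity equation of La Nave-Tian \cite{LaTi16}. The closest precedent for its use here is in K.~Zhang \cite{ZhK21} and Wang-Zhu \cite{WaZh21}, who solve $\Ric(\eta)=\omega(t)$ in order to transfer Bergman kernel estimates to the flow. Guo-Song-Sturm \cite{GSS26} pass from closeness of K\"ahler volume forms to closeness of distances by the segment inequality; their two-sided estimate assumes a lower Ricci bound for both metrics. We smooth by the heat flow instead, a device familiar from \cite{AGS15}. Section 4 follows the pattern of the blow-up arguments in \cite{An90,Pe02,HeNa14}. The slicing in Section 5 goes back to Cheeger-Colding-Tian \cite{ChCoTi02}, and the dimension reduction is Federer's.

\section{Preliminary results}

Put $m=2n$. Constants $C,c,r_0>0$ depend only on $(M,g(0))$, unless stated otherwise, and may change from line to line. For a K\"ahler metric, $\tr$ is the complex trace and $\Delta=\tr\ddb$ is half the Laplace-Beltrami operator. The norm $|df|$ is the Riemannian one. We write $\Box=\partial_t-\Delta$.

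Let $u(t)$ be the Ricci potential, $\Ric(\omega)+\ddb u=\omega$, normalized so that $d\nu=e^{-u}dv/\vol(M)$ is a probability measure. With $a(t)=\int u\,d\nu$ one has
\begin{equation}\label{evol}
\partial_t\omega=\ddb u,\qquad \partial_t\,dv=\Delta u\,dv,\qquad \Box u=u-a .
\end{equation}
Perelman's estimates \cite{Pe02,SeTi08} give
\begin{equation}\label{Per}
|u|+|du|+|\Delta u|+|\partial_tu|\le C .
\end{equation}
His noncollapsing theorem and the noninflating theorem of Q.~Zhang \cite{ZhQ12} give
\begin{equation}\label{vol}
\vol B_t(x,r)\ge cr^m\quad(r\le1),\qquad \vol B_t(x,r)\le Cr^m\quad(r>0).
\end{equation}
We also use Futaki's weighted Poincar\'e inequality \cite[\S2.4]{Fu88}: for real $\phi$,
\begin{equation}\label{Fut}
\int\phi^2d\nu-\Big(\int\phi\,d\nu\Big)^2\le\frac12\int|d\phi|^2d\nu .
\end{equation}

Let $\gamma_s$ be K\"ahler metrics on $M$ with $\partial_s\gamma+\Ric(\gamma)\ge-\e\gamma$, where $\e\ge0$. The flow \eqref{KRF} is an example with $\e=0$. Let $P_{s,s'}$ be the solution operator of $\Box\phi=0$ from time $s$ to time $s'$. Bochner's formula gives $\Box|d\phi|^2\le\e|d\phi|^2-|\mathrm{Hess}\,\phi|^2$. Kato's inequality and the maximum principle then yield the usual Bakry-\'Emery estimate: for Lipschitz $f$,
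\begin{equation}\label{BE}
|dP_{s,s'}f|_{\gamma_{s'}}\le e^{\e(s'-s)}P_{s,s'}\big(|df|_{\gamma_s}\big).
\end{equation}

Finally we recall the classical theory of lower Ricci bounds.

\begin{theorem}[Colding, Cheeger-Colding]\label{CC}
Let $X$ be a pointed Gromov-Hausdorff limit of complete $m$-manifolds $(N_i,x_i)$ with $\Ric\ge-\e_i$, $\e_i\to0$, and $\inf_i\vol B(x_i,1)>0$.
\begin{enumerate}
\item Balls in $X$ have positive finite $\cH^m$-measure. Moreover $X=\R^m$ if and only if, for every $\rho$, $\vol B(x_i,\rho)$ tends to the volume of the Euclidean ball $B^m(\rho)$ \cite{Co97,ChCo97}.
\item Every line in $X$ splits off an isometric factor $\R$ \cite{ChCo96}.
\item Tangent cones of $X$ are metric cones. The points at which no tangent cone splits off $\R^{k+1}$ form a set of Hausdorff dimension at most $k$. The space $X$ is not a half-space \cite[\S\S4--6]{ChCo97}.
\item If $A\subset X$ is closed, $\cH^{m-1}(A)=0$ and $y\notin A$, then $\cH^m$-almost every point is joined to $y$ by a minimal geodesic that misses $A$ \cite[\S3]{ChCo00}.
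\end{enumerate}
\end{theorem}

\section{Approximation of K\"ahler-Ricci flow}

Throughout this section $t\ge1$, $r\le r_0$ and $\e=r^{1/2}$. We put
\[
h_s=r^{-2}g(t+r^2s),\qquad s\in[-1,0].
\]
Let $\gamma_s$, $s\in[-1,0]$, and $\hat\gamma$ be K\"ahler metrics on $M$. Call the pair $(\gamma_s,\hat\gamma)$ \emph{admissible} if
\[
\partial_s\gamma+\Ric(\gamma)\ge-\e\gamma,\qquad |\partial_s\log dv_{\gamma_s}|\le\e,\qquad\Big|\log\frac{dv_{\hat\gamma}}{dv_{\gamma_s}}\Big|\le\e,
\]
and there is a smooth function $w$ on $M\times[-1,0]$ with
\[
|w|\le\e,\qquad(\partial_s-\Delta_{\gamma_s})w\le n-\tr_{\gamma_s}\hat\gamma+\e .
\]

\begin{lemma}\label{MA}
There is a K\"ahler metric $h'$ with $\Ric(h')\ge-\e h'$ such that both $(h_s,h')$ and $(h',h_0)$ are admissible. In the second pair $h'$ is regarded as a constant family.
\end{lemma}

\begin{proof}
Let $\tau=r^{3/2}$ and $\bar u=\tau^{-1}\int_{t-\tau}^tu(\theta)\,d\theta$. By \eqref{Per}, $|\bar u-u(t)|\le C\tau$. The Aubin-Yau theorem \cite{Au78,Ya78} gives a K\"ahler form $\eta=\omega(t)+\ddb\varphi$ with
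\[
\eta^n=e^{\varphi/\tau+\bar u-u(t)}\,\omega(t)^n .
\]
By the maximum principle $|\varphi|\le C\tau^2$, and hence $|\log(\eta^n/\omega(t)^n)|\le C\tau$. Since $\tau\ddb\bar u=\omega(t)-\omega(t-\tau)$, the form $\eta$ solves \eqref{Euler}. In particular $\Ric(\eta)\ge-\eta/\tau$.

Let $h'$ be the metric of $r^{-2}\eta$. Then $\Ric(h')\ge-(r^2/\tau)h'=-\e h'$. By \eqref{evol} and \eqref{Per}, the conditions on volume forms hold with $C\tau\le\e$ in place of $\e$.

It remains to find $w$. For $(h',h_0)$ take $w=-r^{-2}\varphi$, which works because $\Delta_\eta\varphi=n-\tr_\eta\omega(t)$. For $(h_s,h')$ put
\[
W(t')=\varphi+\int_{t'}^t\big(u(\theta)-u(t')\big)\,d\theta,\qquad t'\in[t-r^2,t].
\]
Then $|W|\le C\tau^2$. From $\eta-\omega(t')=\ddb\big(\varphi+\int_{t'}^tu\,d\theta\big)$ and \eqref{evol} we get
\[
\Box W=n-\tr_{\omega(t')}\eta-(t-t')(u-a).
\]
So we may take $w(s)=r^{-2}W(t+r^2s)$. In both cases $|w|\le Cr\le\e$.
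\end{proof}

Admissibility does not give a pointwise comparison of the metrics. It does allow us to transfer distance functions with a small error in $L^2$.

\begin{lemma}\label{heat}
Let $(\gamma_s,\hat\gamma)$ be admissible, $x\in M$ and $f=e^{-d_{\hat\gamma}(x,\cdot)}$. There is a Lipschitz function $F\colon M\to[0,1]$ with
\[
|dF|_{\gamma_0}\le F+C\e^{1/4},\qquad\|F-f\|\le C\e^{1/4}\|f\|,
\]
where $\|\cdot\|$ is the norm of $L^2(dv_{\gamma_0})$.
\end{lemma}

\begin{proof}
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\hat\gamma$ relative to $\gamma_s$, and put $E=\sum_j(\lambda_j-1-\log\lambda_j)$. Admissibility and the inequality $(\sqrt\lambda-1)^2\le\lambda-1-\log\lambda$ give
\begin{equation}\label{E}
0\le E\le2\e-\Box w,\qquad|df|_{\gamma_s}\le(1+\sqrt E)f .
\end{equation}
Set $\delta=\sqrt\e$ and
\[
F=\frac1\delta\int_{-\delta}^0P_{s,0}f\,ds .
\]
By Duhamel's formula,
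\[
\int_{-\delta}^0P_{s,0}E(s)\,ds\le2\e\delta-w(0)+P_{-\delta,0}w(-\delta)\le4\e .
\]
Hence \eqref{BE}, \eqref{E} and the Cauchy-Schwarz inequality give $|dF|_{\gamma_0}\le e^\e\big(F+\sqrt{4\e/\delta}\big)$. This is the first estimate.

In the rest of the proof, integrals and gradients at time $s$ refer to $\gamma_s$. We have $\Box e^{2w}\le(4\e-2E-2|dw|^2)e^{2w}$. Integrating by parts,
\begin{align*}
\frac d{ds}\int f^2e^{2w}
&\le\int e^{2w}\Big(f^2(5\e-2E-2|dw|^2)-2f\langle df,dw\rangle\Big)\\
&\le\int e^{2w}\Big(f^2(5\e-2E)+\tfrac12|df|^2\Big)\\
&\le\int f^2e^{2w}(1+5\e-E).
\end{align*}
At every time $\int f^2e^{2w}=(1+O(\e))\|f\|^2$. Therefore $\int_{-\delta}^0\int f^2E\le C\delta\|f\|^2$, and by \eqref{E}
\[
\int_{-\delta}^0\int|df|^2\le C\delta\|f\|^2 .
\]
Any solution of $\Box\phi=0$ satisfies
\begin{align*}
\frac d{ds}\int(\phi-f)^2&\le-\int\langle d\phi-df,d\phi\rangle+\e\int(\phi-f)^2\\
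&\le\frac14\int|df|^2+\e\int(\phi-f)^2 .
\end{align*}
Thus $\|P_{s,0}f-f\|^2\le C\delta\|f\|^2$ for $s\in[-\delta,0]$. Averaging over $s$ gives the second estimate.
\end{proof}

For the rest of this section, $d,B$ refer to $h_0$ and $d',B'$ refer to $h'$. Put
\[
f_x=e^{-d(x,\cdot)},\qquad f'_x=e^{-d'(x,\cdot)}.
\]
Norms are taken in $L^2(\mu)$, where $\mu=dv_{h_0}=e^{O(\e)}dv_{h'}$. Let $\alpha=\frac1{20(n+2)}$, and write $x\sim x'$ if $\|f_x-f'_{x'}\|\le r^\alpha$. This relation, and not the identity map of $M$, will be our Gromov-Hausdorff correspondence.

\begin{proposition}\label{GH}
Unit balls of $h'$ have volume at least $c$. For each $x$ there is an $x'$ with $x\sim x'$, and for each $x'$ there is such an $x$. If $x\sim x'$ and $y\sim y'$, then
\[
\big|e^{-d(x,y)}-e^{-d'(x',y')}\big|\le Cr^{\alpha/(n+2)}.
\]
\end{proposition}

\begin{proof}
By \eqref{vol},
\begin{equation}\label{doubling}
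\int f_x\,d\mu\le C,\qquad\mu(B(x,\rho))\ge c\rho^{2n}\|f_x\|^2\quad(\rho\le1),
\end{equation}
and $\|f_x\|\ge c$. By Bishop-Gromov, \eqref{doubling} also holds for $f'_x$ and $B'$. Define $\sigma$ by $\sigma^{n+2}=\e^{1/4}$. The following two remarks apply to either metric.

(A) If $\|\psi\|\le C\rho^{n+2}\|f_x\|$ and $\rho$ is small, then $|\psi|\le\rho$ somewhere in $B(x,\rho)$. This is immediate from \eqref{doubling}.

(B) If $F\ge0$, $|dF|\le F+\sigma$ and $F(y)\ge1-C\sigma$, then $\|(f_y-F)_+\|\le C\sqrt\sigma$. Indeed, $\log(F+\sigma)$ is $1$-Lipschitz, so $F+\sigma\ge F(y)f_y$. Hence $f_y-F\le C\sigma$ and $(f_y-F)_+^2\le C\sigma f_y$.

Lemmas \ref{MA} and \ref{heat} give, for each $x$, functions $F_x,G_x\colon M\to[0,1]$ with
\begin{align*}
|dF_x|_{h'}&\le F_x+\sigma,&\|F_x-f_x\|&\le C\sigma^{n+2}\|f_x\|,\\
|dG_x|_{h_0}&\le G_x+\sigma,&\|G_x-f'_x\|&\le C\sigma^{n+2}\|f'_x\|.
\end{align*}

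\emph{Noncollapsing.} By (A), $G_x(y)\ge1-2\sigma$ for some $y\in B'(x,\sigma)$. By (B),
\[
2\|f'_x\|\ge\|G_x\|\ge\|f_y\|-C\sqrt\sigma\ge c .
\]
With \eqref{doubling} this proves the first assertion. From now on the roles of the two metrics are symmetric.

\emph{Existence of $x'$.} Given $x$, use (A) to choose $x'$ with $F_x(x')\ge1-2\sigma$. Use (A) again to choose $y\in B'(x',\sigma)$ at which
\[
|F_x-f_x|+|G_{x'}-f'_{x'}|\le\sigma .
\]
Since $F_x$ is $2$-Lipschitz for $d'$, we get $f_x(y)\ge1-C\sigma$, that is, $d(x,y)\le C\sigma$. Also $G_{x'}(y)\ge1-2\sigma$, and so $G_{x'}(x)\ge1-C\sigma$. Now (B) gives
\[
\|(f'_{x'}-F_x)_+\|+\|(f_x-G_{x'})_+\|\le C\sqrt\sigma .
\]
Replacing $F_x$ by $f_x$ and $G_{x'}$ by $f'_{x'}$, we find
\[
\|f_x-f'_{x'}\|\le C\sqrt\sigma=Cr^{1/(16(n+2))}\le r^\alpha .
\]
By symmetry, every $x'$ is related to some $x$.

\emph{Distances.} Let $\rho=r^{\alpha/(n+2)}$. By (A) there is $z\in B(y,\rho)$ at which $|f_x-f'_{x'}|+|f_y-f'_{y'}|\le\rho$. Then $f'_{y'}(z)\ge1-2\rho$, so $d'(y',z)\le C\rho$. Therefore
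\[
|f_x(y)-f'_{x'}(y')|\le|f_x(z)-f'_{x'}(z)|+C\rho\le C\rho.\qedhere
\]
\end{proof}

Define a smoothed volume ratio by
\[
\Theta(x,t,r)=c_mr^{-m}\int_Me^{-2d_t(x,\cdot)/r}\,dv_{g(t)},
\]
where $c_m$ is chosen so that the value on $\R^m$ is $1$. By \eqref{vol}, $\Theta\le C$.

\begin{corollary}\label{blow}
\begin{enumerate}
\item If $t\ge1$ and $0<\rho\le r\le r_0$, then $\Theta(x,t,\rho)\ge\Theta(x,t,r)-Cr^\alpha$.
\item If $s_i\ge1$ and $r_i\to0$, then a subsequence of $(M,r_i^{-2}g(s_i),x_i)$ converges to a space $X$ as in Theorem \ref{CC}. Moreover $X=\R^m$ if and only if $\liminf\Theta(x_i,s_i,r_i)\ge1$ along that subsequence.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $x\sim x'$. By Bishop-Gromov, the function
\[
\vartheta(\rho)=e^{-m\sqrt\e\rho}\,\frac{\vol_{h'}B'(x',\rho)}{\vol B^m(\rho)}
\]
is nonincreasing and at most $1$. For $\lambda\in[\frac12,1]$ we have $\Theta(x,t,\lambda r)=c_m\lambda^{-m}\|f_x^{1/\lambda}\|^2$ and $\|f_x^{1/\lambda}-(f'_{x'})^{1/\lambda}\|\le2r^\alpha$. The layer cake formula for $f'_{x'}$ therefore gives
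\begin{equation}\label{cake}
\Theta(x,t,\lambda r)=\frac{2^{m+1}}{m!}\int_0^\infty\vartheta(\lambda\rho)\,\rho^me^{-2\rho}\,d\rho+O(r^\alpha).
\end{equation}
Thus $\Theta(x,t,\lambda r)\ge\Theta(x,t,r)-Cr^\alpha$. Summing over dyadic scales proves (1).

For (2), choose $x_i'\sim x_i$. By Proposition \ref{GH}, the given sequence has the same pointed limits as the noncollapsed sequence $(M,h'_i,x'_i)$. By \eqref{cake}, $\liminf\Theta(x_i,s_i,r_i)\ge1$ if and only if $\vartheta_i(\rho)\to1$ for every $\rho$. Now apply Theorem \ref{CC}(1).
\end{proof}

\section{$\e$-regularity of K\"ahler-Ricci flow}

Write $Q(x,t,\rho)=\overline{B}_t(x,\rho)\times[t-\rho^2,t]$. We first show that $\Theta$ does not drop much when the base point moves backward in time through a region of bounded curvature.

\begin{lemma}\label{time}
Let $t\ge1$ and $0<\rho\le r\le1$. Suppose $|\Rm|\le4\rho^{-2}$ on $Q(x,t,\rho)$. Then
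\[
\Theta(y,s,r)\ge\Theta(x,t,r)-C\rho/r\qquad\text{for all }(y,s)\in Q(x,t,\rho).
\]
\end{lemma}

\begin{proof}
Solve $\Box\phi=0$ on $M\times[s,t]$ with $\phi(\cdot,s)=e^{-2d_s(y,\cdot)/r}$. Then $0<\phi\le1$, and $|d\phi|\le2\phi/r$ by \eqref{BE}. Hence $\phi(\cdot,t)\ge\phi(x,t)e^{-2d_t(x,\cdot)/r}$. The time derivative of $\int\phi\,dv$ is $\int\phi\,\Delta u\,dv\le C\int\phi\,dv$. It follows that
\[
\phi(x,t)\,\Theta(x,t,r)\le e^{C\rho^2}\Theta(y,s,r).
\]
So it suffices to show that $1-\phi(x,t)\le C\rho/r$.

On $B=\overline B_t(x,\rho)$ the metrics at times in $[s,t]$ are uniformly equivalent. Thus $1-\phi(\cdot,s)\le C\rho/r$ on $B$. With the fixed cutoff $\chi=(1-d_t(x,\cdot)/\rho)_+$, the time derivative of $\int(1-\phi)\chi\,dv$ equals
\[
\frac12\int\langle d\phi,d\chi\rangle\,dv+\int(1-\phi)\chi\,\Delta u\,dv\le C\rho^{m-1}/r .
\]
So $\int(1-\phi)\chi\,dv\le C\rho^{m+1}/r$ at time $t$. Since $\int\chi\,dv\ge c\rho^m$ and $\phi(\cdot,t)$ is $2/r$-Lipschitz, the claim follows.
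\end{proof}

Below, $d_{GH}$ between two balls is the distance between them as spaces pointed at their centers.

\begin{proposition}\label{epsreg}
There is $\e_0>0$ with the following property. If $t\ge2$, $r\le\e_0$ and $d_{GH}(B_t(x,r),B^m(r))<\e_0r$, then $|\Rm|\le4(\e_0r)^{-2}$ on $Q(x,t,\e_0r)$.
\end{proposition}

\begin{proof}
Suppose not. Take counterexamples $(x,t,r)$ for a sequence $\e_0\to0$; we suppress the index. Put $\hat r=\sqrt{\e_0}\,r$. Then $(M,\hat r^{-2}g(t),x)\to\R^m$, so $\Theta(x,t,\hat r)\ge1-o(1)$ by Corollary \ref{blow}(2).

Set $\rho_j=2^{-j}\e_0r$ and $(y_0,s_0)=(x,t)$. As long as $Q(y_j,s_j,\rho_j)$ contains a point with $|\Rm|\ge4\rho_j^{-2}$, take the least $\rho\in[0,\rho_j]$ for which $Q(y_j,s_j,\rho)$ contains such a point, and call that point $(y_{j+1},s_{j+1})$. If $\rho=0$, the point has not moved. If $\rho>0$, then $|\Rm|\le4\rho_j^{-2}\le4\rho^{-2}$ on $Q(y_j,s_j,\rho)$, and Lemma \ref{time} applies. In both cases
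\[
\Theta(y_{j+1},s_{j+1},\hat r)\ge\Theta(y_j,s_j,\hat r)-C\rho_j/\hat r .
\]
All these points lie in the compact set $M\times[1,t]$, so the process stops at some $k\ge1$. Then
\begin{equation}\label{pick}
|\Rm|(y_k,s_k)\ge\rho_k^{-2},\qquad|\Rm|\le4\rho_k^{-2}\ \text{ on }Q(y_k,s_k,\rho_k).
\end{equation}
The total loss in $\Theta$ is at most $C\sqrt{\e_0}$. By Corollary \ref{blow}(1), $\Theta(y_k,s_k,\rho_k)\ge1-o(1)$. By Corollary \ref{blow}(2), $(M,\rho_k^{-2}g(s_k),y_k)$ subconverges to $\R^m$.

On the other hand, \eqref{pick}, \eqref{vol} and Shi's local estimates \cite{Sh89} show that a subsequence converges smoothly near $y_k$. The limit has $|\Rm|\ge1$ at the base point, a contradiction.
\end{proof}

\section{Regularity of the limit space}

By a \emph{blow-up limit} we mean a space $X$ as in Corollary \ref{blow}(2), with $s_i\ge2$. By a diagonal argument, tangent cones of blow-up limits are blow-up limits. Likewise, any sequence $(M_\infty,\lambda_j^{-1}d,x_j)$ with $\lambda_j\to0$ subconverges to a blow-up limit.

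Let $X$ be $M_\infty$ or a blow-up limit. Let $\cR(X)$ be the set of points at which some tangent cone is $\R^m$, and let $\cS(X)$ be its complement. For $X=M_\infty$ we write simply $\cR$ and $\cS$.

If $x\in\cR(X)$, there are arbitrarily small $r$ with $d_{GH}(B(x,r),B^m(r))<\e_0r/2$. For any ball with this property and $r\le\e_0$, Proposition \ref{epsreg} applies to the approximating balls. By Shi's estimates and \eqref{vol}, $B(x,\e_0r)$ is then a smooth Riemannian manifold with $|\Rm|\le4(\e_0r)^{-2}$, and the convergence is smooth there.

So $\cR(X)$ is open, and the metrics converge on it in the $C^\infty$ Cheeger-Gromov sense. No subsequence is needed for this, because the limit metric is determined by the distance of $X$. Along a subsequence the complex structures converge too, so the limit is K\"ahler. On $\cR$ we call the limit metric $g_\infty$.

\subsection{Singularities of blow-up limits}

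\begin{proposition}\label{codim}
Every blow-up limit $X$ satisfies $\dim_{\cH}\cS(X)\le m-4$. If $n=1$, then $\cS(X)$ is empty.
\end{proposition}

\begin{proof}
By Theorem \ref{CC}(3), it suffices to show that a blow-up limit of the form $X=\R^\ell\times C(Z)$ with $\ell\ge m-3$ is $\R^m$. Take a counterexample with $\ell$ maximal. Write it as the limit of $(M,r_i^{-2}g(s_i),x_i)$, with $x_i$ converging to the vertex.

By maximality and Theorem \ref{CC}(2), $C(Z)$ contains no line. Hence $Z$ has diameter less than $\pi$. Minimal geodesics between points other than the vertex therefore avoid the vertex, and $Z$ is a connected length space. As $X$ has dimension $m$ and is neither $\R^m$ nor a half-space, $\ell\le m-2$.

At a point off the axis $\R^\ell\times\{\text{vertex}\}$, every tangent cone contains the radial line and so splits off $\R^{\ell+1}$. By maximality it is Euclidean. Thus $X$ is smooth off the axis, and $Z$ is a closed smooth manifold of dimension $1$ or $2$.

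Let $d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$. By \eqref{Per}, the Ricci form of $g(s_i)$ satisfies
\begin{equation}\label{ricform}
\Ric=\omega-d(d^cu),\qquad|\omega|\le Cr_i^2,\qquad|d^cu|\le Cr_i,
\end{equation}
where the norms refer to $r_i^{-2}g(s_i)$. So the Ricci forms tend to zero as currents on $\cR(X)$, and $\cR(X)$ is Ricci-flat.

\emph{Case $\ell=m-3$.} The surface $Z$ has constant curvature $1$. It is orientable, because $\cR(X)$ is a complex manifold. So $Z$ is the unit sphere and $X=\R^m$, a contradiction.

\emph{Case $\ell=m-2$.} Here $Z$ is a circle of length $2\pi\beta$ with $0<\beta<1$. Let $\xi\colon X\to\R^{m-2}$ be the projection, let $\varrho$ be the distance to the axis, and let $T=\{|\xi|\le1,\ \varrho=1\}$. Let $\Phi_i$ be the embeddings of a neighborhood of $T$ into $M$ given by the smooth convergence. We use the rescaled metrics on $M$.

There are smooth maps $(\xi_i,\varrho_i)$ on $B(x_i,3)$ which have uniformly bounded gradient, converge uniformly to $(\xi,\varrho)$, and satisfy $(\xi_i,\varrho_i)\circ\Phi_i=(\xi,\varrho)$ on a fixed neighborhood of $T$. To construct them, realize the Gromov-Hausdorff convergence in a common metric space and extend each component of $(\xi,\varrho)$ to a $1$-Lipschitz function on it. Restrict to $M$, smooth, and glue to $(\xi,\varrho)\circ\Phi_i^{-1}$ by a fixed cutoff near $T$.

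For $|z|<1$ put
\[
\Sigma_{i,z}=\{y\in B(x_i,3):\ \xi_i(y)=z,\ \varrho_i(y)\le1\}.
\]
For large $i$ this set lies in $B(x_i,2)$, and its points with $\varrho_i=1$ are close to $\Phi_i(T)$. So, if $z$ is a regular value of $\xi_i$, then $\Sigma_{i,z}$ is a compact oriented surface whose boundary is the single loop $\Phi_i(\{\xi=z,\varrho=1\})$. By Sard's theorem, the coarea formula and \eqref{vol}, we can choose a regular value $z_i$ for which $\Sigma_i=\Sigma_{i,z_i}$ has area bounded independently of $i$. By \eqref{ricform} and Stokes' theorem,
\[
\int_{\Sigma_i}\Ric=\int_{\Sigma_i}\omega-\int_{\partial\Sigma_i}d^cu\longrightarrow0 .
\]
The Ricci form is the curvature of $K_M^{-1}$. Hence the holonomy of $K_M^{-1}$ around $\partial\Sigma_i$ tends to $1$.

Along a subsequence the loops $\partial\Sigma_i$ converge smoothly to a circle $\{\xi=z,\varrho=1\}$. Parallel transport around this circle fixes $\R^{m-2}$ and rotates the orthogonal plane through $\pm2\pi\beta$. It commutes with the complex structure, so that plane is a complex line. Its complex determinant is therefore $e^{\pm2\pi\sqrt{-1}\beta}\ne1$, a contradiction.
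\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $x\in\cR$ let $r_{\Rm}(x)$ be the supremum of all $\rho\le1$ such that $B(x,\rho)\subset\cR$ and $|\Rm|\le\rho^{-2}$ on this ball. Put $r_{\Rm}=0$ on $\cS$. If $\lambda_j\to0$ and $(M_\infty,\lambda_j^{-1}d,x_j)\to(X,x)$, then
\begin{equation}\label{semi}
x\in\cR(X)\quad\Longleftrightarrow\quad\liminf_{j\to\infty}\lambda_j^{-1}r_{\Rm}(x_j)>0 .
\end{equation}
Indeed, if $x$ is regular, there is $r>0$ such that $B(x_j,\lambda_jr)$ is $\e_0\lambda_jr/2$-close to a Euclidean ball for large $j$. As noted at the start of this section, this gives $r_{\Rm}(x_j)\ge\e_0\lambda_jr/2$. Conversely, the right side of \eqref{semi}, together with \eqref{vol} and Cheeger-Gromov compactness, makes $X$ a $C^1$ Riemannian manifold near $x$.

\medskip
\emph{Step 1: the dimension of $\cS$.} If $n=1$, then $\cS$ is empty by \eqref{semi} and Proposition \ref{codim}. Let $n\ge2$, and suppose $\cH^b(\cS)>0$ for some $b>m-4$. By the density theorem for Hausdorff content \cite[2.10.19]{Fe69}, there are $x\in\cS$, $\kappa>0$ and $\lambda_j\to0$ with
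\[
\cH^b_\infty\big(\cS\cap\overline B(x,\lambda_j)\big)\ge\kappa\lambda_j^b .
\]
After rescaling, these sets subconverge to a compact subset $K$ of a blow-up limit $X$. Hausdorff content is upper semicontinuous under convergence of compact sets, so $\cH^b_\infty(K)\ge\kappa$. But $K\subset\cS(X)$ by \eqref{semi}. This contradicts Proposition \ref{codim}.

\medskip
\emph{Step 2: $d$ is induced by $g_\infty$.} Fix $\zeta\in(0,1)$. We claim that there is $\kappa>0$ such that, for all sufficiently small $\lambda$:
\begin{enumerate}
\item[(i)] every ball of radius $\zeta\lambda$ in $M_\infty$ contains a point with $r_{\Rm}\ge\kappa\lambda$;
\item[(ii)] any two points $y,z$ with $r_{\Rm}\ge\kappa\lambda$ and $d(y,z)\le3\lambda$ are joined in $\cR$ by a path of length at most $d(y,z)+\zeta\lambda$.
\end{enumerate}

If no $\kappa$ satisfies (i), there are $\lambda_j\to0$ and balls of radius $\zeta\lambda_j$ on which $r_{\Rm}\le\lambda_j/j$. By \eqref{semi}, some blow-up limit then contains a ball of singular points. This contradicts Proposition \ref{codim} and Theorem \ref{CC}(1).

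Fix $\kappa$ as in (i), and suppose (ii) fails for points $y_j,z_j$ and $\lambda_j\to0$. After rescaling by $\lambda_j^{-1}$, these points subconverge to points $y,z$ of a blow-up limit $X$, which are regular by \eqref{semi}. Apply Theorem \ref{CC}(4) to $A=\cS(X)$ and a suitable point near $z$. We get a path in $\cR(X)$ from $y$ to $z$ of length less than $d_X(y,z)+\zeta/2$.

By \eqref{semi} and compactness of the path, there is $\kappa'>0$ such that, for large $j$, $r_{\Rm}\ge\kappa'\lambda_j$ at all points approximating the path. Divide the path into finitely many arcs shorter than $\kappa'/2$. Approximate the division points in $M_\infty$, using $y_j,z_j$ for the ends, and join consecutive ones by minimal geodesics. These geodesics lie in $\cR$, and for large $j$ their total length is at most $d(y_j,z_j)+\zeta\lambda_j$. This contradiction proves (ii).

By (i), $\cR$ is dense. Given distinct $y,z\in\cR$, divide a minimal geodesic between them into $N$ arcs of length $\lambda=d(y,z)/N$. For large $N$ we have $r_{\Rm}\ge\kappa\lambda$ at $y$ and $z$. Move each interior division point by less than $\zeta\lambda$ using (i), and join consecutive points using (ii). The result is a path in $\cR$ of length at most $(1+3\zeta)d(y,z)$. Since $\zeta$ is arbitrary, $d$ restricts to the length metric of $(\cR,g_\infty)$, and $M_\infty$ is its completion.

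\medskip
\emph{Step 3: the soliton equation.} We use the well-known monotonicity of $a(t)$; see for instance \cite{Zh11}. By \eqref{Fut}, the symmetric form
\[
q(\phi,\psi)=\frac12\int\langle d\phi,d\psi\rangle\,d\nu-\int\phi\psi\,d\nu+\int\phi\,d\nu\int\psi\,d\nu
\]
is nonnegative. Put $H=\Delta u-\frac12|du|^2+u-a$. From \eqref{evol} and integration by parts,
\[
\dot a=q(u,u)\ge0,\qquad q(u,\phi)=-\int H\phi\,d\nu .
\]
Since $a$ is bounded, $\int_{t_i-1}^{t_i}\dot a\,dt\to0$. The Cauchy-Schwarz inequality for $q$ gives
\begin{equation}\label{CS}
\Big(\int H\phi\,d\nu\Big)^2\le\dot a\int|d\phi|^2d\nu .
\end{equation}
Let $\nabla\nabla u=(u_{jk})$ and $\nabla\bar\nabla u=(u_{j\bar k})$. We have the standard identities \cite{SeTi08}
\[
\Box\Delta u=\Delta u-|\nabla\bar\nabla u|^2,\qquad\Box\tfrac12|du|^2=\tfrac12|du|^2-|\nabla\nabla u|^2-|\nabla\bar\nabla u|^2 .
\]
Together with \eqref{evol} they give
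\begin{equation}\label{H}
\Box H=H+|\nabla\nabla u|^2-\dot a .
\end{equation}

Let $x\in\cR$ and $x_i\to x$. By Proposition \ref{epsreg} and Shi's estimates, the flows subconverge smoothly on $Q(x_i,t_i,\rho)$ for some fixed $\rho>0$. The function $u$ is bounded and $\Delta u=n-\tr\Ric$. So, after shrinking $\rho$, elliptic estimates bound all spatial derivatives of $u$ there. By \eqref{evol} these derivatives are uniformly Lipschitz in time. Hence $u$ and $H$ subconverge uniformly, with all their spatial derivatives.

Integrating \eqref{CS} in time, with test functions supported in these neighborhoods, shows that the limit of $H$ is zero. Integrating \eqref{H} in time then shows that the limit of $\nabla\nabla u$ vanishes, including at the final time by continuity.

Thus a subsequence of $u(t_i)$ converges smoothly on $\cR$ to a function $u_\infty$ with
\[
\Ric(\omega_\infty)+\ddb u_\infty=\omega_\infty,\qquad\nabla\nabla u_\infty=0 .
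\]
So $g_\infty$ is a shrinking K\"ahler-Ricci soliton, and Theorem \ref{main} is proved. \qed

\begin{thebibliography}{ChCoTi02}

\bibitem[AGS15]{AGS15} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Bakry-\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).

\bibitem[An90]{An90} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem[Au78]{Au78} T. Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

\bibitem[Ba18]{Ba18} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).

\bibitem[Ca85]{Ca85} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).

\bibitem[ChCo96]{ChCo96} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

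\bibitem[ChCo97]{ChCo97} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[ChCo00]{ChCo00} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. II}, J. Differential Geom. 54 (2000).

\bibitem[ChCoTi02]{ChCoTi02} J. Cheeger, T. Colding and G. Tian, \emph{On the singularities of spaces with bounded Ricci curvature}, Geom. Funct. Anal. 12 (2002).

\bibitem[ChWa20]{ChWa20} X. Chen and B. Wang, \emph{Space of Ricci flows (II)}, arXiv:1405.6797; Part B in J. Differential Geom. 116 (2020).

\bibitem[Co97]{Co97} T. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem[Fe69]{Fe69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Fu88]{Fu88} A. Futaki, \emph{K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, 1988.

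\bibitem[GSS26]{GSS26} B. Guo, J. Song and J. Sturm, \emph{Geometric stability for complex Monge-Amp\`ere equations}, arXiv:2609.28978.

\bibitem[HeNa14]{HeNa14} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\e$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

\bibitem[LaTi16]{LaTi16} G. La Nave and G. Tian, \emph{A continuity method to construct canonical metrics}, Math. Ann. 365 (2016).

\bibitem[Pe02]{Pe02} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Ru08]{Ru08} Y. Rubinstein, \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math. 218 (2008).

\bibitem[SeTi08]{SeTi08} N. Sesum and G. Tian, \emph{Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).

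\bibitem[Sh89]{Sh89} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem[TiZh13]{TiZh13} G. Tian and Z. L. Zhang, \emph{Regularity of K\"ahler-Ricci flow}, announcement, arXiv, April 2013.

\bibitem[TiZh16]{TiZh16} G. Tian and Z. L. Zhang, \emph{Regularity of K\"ahler-Ricci flows on Fano manifolds}, Acta Math. 216 (2016); arXiv:1310.5897.

\bibitem[TZZZZ]{TZZZZ} G. Tian, Q. S. Zhang, Z. L. Zhang, M. Zhu and X. Zhu, \emph{Laplace comparison on K\"ahler Ricci flow and convergence}, arXiv:2509.14820.

\bibitem[WaZh21]{WaZh21} F. Wang and X. Zhu, \emph{Tian's partial $C^0$-estimate implies Hamilton-Tian's conjecture}, Adv. Math. 381 (2021); arXiv:2002.05501.

\bibitem[Ya78]{Ya78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

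\bibitem[ZhK21]{ZhK21} K. Zhang, \emph{Some refinements of the partial $C^0$ estimate}, Anal. PDE 14 (2021).

\bibitem[ZhQ12]{ZhQ12} Q. S. Zhang, \emph{Bounds on volume growth of geodesic balls under Ricci flow}, Math. Res. Lett. 19 (2012); arXiv:1107.4262.

\bibitem[Zh11]{Zh11} Z. L. Zhang, \emph{K\"ahler Ricci flow on Fano manifolds with vanished Futaki invariants}, arXiv:1010.5959.

\end{thebibliography}

\end{document}
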